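\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[plainpages=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{On four-dimensional Ricci shrinkers with a Killing field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a four-dimensional Ricci shrinker has bounded curvature if it carries a Killing field with isolated zeros. In particular, this holds for all toric shrinkers. No curvature condition and no complex structure are assumed. We also describe the ends of these shrinkers and bound their Betti numbers in terms of the entropy alone. The case without symmetry remains open.
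\end{abstract}

\tableofcontents

\section{Introduction}

By a Ricci shrinker $(M^n,g,f)$ we mean a complete connected Riemannian manifold with a function $f$ such that
\begin{align}\label{eq:shrinker}
\Rc+\na^2 f=\frac12 g,\qquad R+|\na f|^2=f.
\end{align}
Its entropy is $\boldsymbol\mu=\log\int (4\pi)^{-n/2}e^{-f}\,dV$. Shrinkers model the finite-time singularities of the Ricci flow, and they are classified for $n\le3$ (see \cite{Ha95,CCZ}). For $n=4$, three questions precede any classification. Is the curvature bounded? What do the ends look like? Does the entropy control the topology?

Munteanu and Wang showed that a scalar curvature bound implies a full curvature bound in dimension four \cite{MW15}. Under this bound, they described the geometry at infinity when $R$ tends to zero or stays away from zero \cite{MW15,MW19}. For K\"ahler surfaces, Li and Wang \cite{LW26} proved that the scalar curvature is always bounded, which completed the classification in \cite{CDS,CCD,BCCD}. Li and Zhang \cite{LZ26} have since bounded the scalar curvature of K\"ahler shrinkers in every dimension, by adapting an estimate of Jian and Song \cite{JS26}. Both proofs depend on the parallel complex structure. In the Riemannian setting, recent curvature estimates such as \cite{LOQW} still assume that $R$ is bounded. Blowup limits along the flow lines of $\na f$ are studied without this assumption in \cite{BB}, and four-dimensional shrinkers of cohomogeneity one are classified in \cite{Coh}.

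We answer the three questions in the presence of a single Killing field. Call an end \emph{conical} if $f|\Rm|$ is bounded on it. Such an end is smoothly asymptotic to a cone; see \cite{KW15,MW15}. Call an end \emph{cylindrical} if all pointed limits of $(M,g)$ along it are smooth and isometric to one and the same shrinker among
\[
(S^3/\Gamma)\times\R,\qquad S^2\times\R^2,\qquad \RP^2\times\R^2 .
\]

\begin{thm}[\textbf{Main result}]\label{thm:main}
Let $(M^4,g,f)$ be a Ricci shrinker with a Killing field $K$ such that $Kf=0$. Suppose that, outside a compact set, every zero of $K$ is isolated or is a critical point of $f$. Then $(M,g)$ has bounded curvature and finite topological type, and each of its ends is conical or cylindrical.
\end{thm}

The condition $Kf=0$ is almost automatic. Any Killing field satisfies $\na^2(Kf)=0$. Hence either $M$ splits off a line, and is then known from the three-dimensional classification, or $Kf$ is constant. This constant is zero because $f$ has a minimum.

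A generic generator of an effective $T^2$-action on a four-manifold has isolated zeros. We therefore obtain the following.

\begin{cor}\label{cor:toric}
A four-dimensional Ricci shrinker has bounded curvature if it has a Killing field with isolated zeros, and in particular if its isometry group contains a two-torus.
\end{cor}

On a K\"ahler shrinker, $K=J\na f$ vanishes exactly at the critical points of $f$. So Theorem \ref{thm:main} also contains the curvature bound of \cite{LW26}.

Our second theorem is uniform. The compactness theorem of Haslhofer and M\"uller \cite{HM15} controls a shrinker only at bounded distance from the minimum of $f$. The next result needs no diameter bound.

\begin{thm}[\textbf{Entropy controls topology}]\label{thm:top}
Let $(M^4,g,f)$ be a Ricci shrinker, compact or not, with $\boldsymbol\mu\ge-A$ and with a Killing field whose zeros are isolated. Then the Betti numbers and the number of ends of $M$ are at most $C(A)$. The closed simply connected shrinkers of this kind have finitely many diffeomorphism types.
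\end{thm}

These results fall short of the general problem. We do not prove that every four-dimensional shrinker has bounded curvature; Remark \ref{rem:open} explains what is missing.

Both theorems follow from a decomposition with uniform constants. For $A>0$, let $\MM(A)$ be the class of four-dimensional shrinkers with $\boldsymbol\mu\ge-A$. Let $\KK(A)\subset\MM(A)$ consist of those having a Killing field $K$ with
\begin{align}\label{eq:K}
Kf=0,\qquad K\ne0\quad\text{on}\quad\{f\ge A\}\cap\{\na f\neq0\}.
\end{align}
A \emph{tube} is a component of a set $\{a<f<b\}$ on which $f$ has no critical point.

\begin{thm}[\textbf{Structure theorem}]\label{thm:structure}
There are constants $\Lambda$ and $C$, depending only on $A$, with the following property. Every $(M,g,f)\in\KK(A)$ contains at most $C$ open sets $\Omega_j$, each a component of some $\{f>a_j\}$ with $a_j\le\Lambda$, such that
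\[
|\Rm|\le \Lambda/f\qquad\text{on}\quad\{f\ge\Lambda\}\setminus\bigcup\nolimits_j\Omega_j .
\]
Each $\Omega_j$ is of one of the following two kinds.
\begin{enumerate}[label=\textnormal{(\Alph*)}]
\item It is a conical or cylindrical end, on which $|\Rm|\le C$ and $R\le f/2$.
\item It is the union of a tube $T_j$, between the levels $a_j$ and $b_j$, and a compact cap $Z_j$ bounded by the top of $T_j$. On $\overline{T_j}$ we have $|\Rm|\le 10R\le 5f$. On $Z_j$ we have
\[
|f-b_j|\le C,\qquad d(\cdot,\partial Z_j)\le Cb_j^{-1/2}.
\]
\end{enumerate}
\end{thm}

\begin{proof}[Outline of proof of Theorem \ref{thm:structure}]
Two ideas come from \cite{LW26}: a Killing field can transport a neck along a level set of $f$, and the scalar curvature of a neck obeys an approximate ODE along $\na f$. In \cite{LW26}, the necks come from a classification of blowup limits, in which $J$ supplies a second parallel vector field. No such field is available here. We also have no lower bound for $|K|$, and we do not know that $M$ has only one end. We therefore start from a bounded level of $f$ and work outward, in three steps.
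\begin{itemize}
\item The conjugate heat kernel based at a distant point is almost self-similar at some time when it is concentrated at a bounded level of $f$. By Bamler's theory, either the point has curvature $O(1/f)$, or it lies above a neck.
\item The orbits of $K$ spread this neck over a whole component of the level set. Otherwise $K$ would be tangent to a sphere or a projective plane, and would vanish there. The neck then persists along $\na f$, unless it opens into a cone or $R$ becomes comparable to $f$.
\item In the last case the manifold closes up at once. Indeed, the diffusion generated by $\Delta_f$ has to descend through the thin part of the tube. If it started much higher, it would see more scalar curvature than the evolution equation of $R$ allows.\qedhere
\end{itemize}
\end{proof}

Section 2 collects the results that we use. Section 3 shows that necks spread and persist, and Section 4 proves the structure theorem. Theorems \ref{thm:main} and \ref{thm:top} are deduced in Section 5.

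\section{Preliminaries}

From now on $n=4$ and $\Delta_f=\Delta-\langle\na f,\na\,\cdot\,\rangle$. On any shrinker $R\ge0$ \cite{Chen}, so $\sqrt f$ is $\frac12$-Lipschitz. Moreover,
\begin{align}\label{eq:ids}
\Delta f=2-R,\qquad \Delta_ff=2-f,\qquad \langle\na f,\na R\rangle=\Delta R+2|\Rc|^2-R .
\end{align}
The function $f$ is proper and $|\{f\le c\}|\le C(1+c)^2$ \cite{CZ10,HM11}. In $\MM(A)$, a ball of radius $r$ on which $R\le r^{-2}$ has volume at least $\kappa(A)r^4$ \cite[Theorem 22]{LW20}.

Let $\varphi_u$ be the flow of $\na f$. For $t<0$ put
\[
g(t)=|t|\,\varphi_{-\log|t|}^*\,g,\qquad F(\cdot,t)=|t|\,f\circ\varphi_{-\log|t|}.
\]
Then $g(t)$ is a Ricci flow with $g(-1)=g$. With respect to $g(t)$,
\begin{align}\label{eq:F}
\partial_tF=-|t|R,\qquad |\na F|^2=F-t^2R,\qquad \na^2F=\tfrac12 g(t)-|t|\Rc .
\end{align}
We write $\NN_x(\tau)$ for the pointed Nash entropy of this flow based at $(x,-1)$.

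The next theorem collects results of Perelman \cite{Pe} and Bamler \cite{Bam1,Bam2,Bam3}. Li and Wang \cite{LW20,LW24} extended them to the flows of shrinkers, without any curvature assumption; see in particular \cite[Theorem 1.6 and Section 6]{LW24}.

\begin{thm}\label{thm:quoted}
The following statements hold in $\MM(A)$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\NN_x(\tau)$ is nonincreasing in $\tau$ and takes values in $[-A,0]$.
\item There is a universal $\ep_0>0$ such that $\NN_x(\tau)\ge-\ep_0$ implies $|\Rm|(x)\le \ep_0^{-2}\tau^{-1}$.
\item Let $x_i\in M_i$ and $\tau_i>0$. Suppose that $\NN_{x_i}(\tau_i/L)-\NN_{x_i}(L\tau_i)\to0$ for every $L>1$. Then a subsequence of the flows $\tau_i^{-1}g_i(-1+\tau_it)$, $t<0$, converges to the flow of a complete orbifold shrinker $Y$ with isolated singularities. The convergence is smooth on the regular part. There, the conjugate heat kernel measures based at $(x_i,-1)$ converge to the normalized weighted volume of $Y$. Moreover, $\NN_{x_i}(\tau_i)\to\boldsymbol\mu(Y)$.
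\item For $\alpha\in(0,\frac12)$ there is $\beta>0$ with the following property. Suppose that $|B_{t_0}(x,r)|\ge\alpha r^4$ and that $|\Rm|\le(\alpha r)^{-2}$ on this ball at time $t_0$. Then $|\Rm|\le(\beta r)^{-2}$ on $B_{t_0}(x,r/2)$ at all negative times in $[t_0,t_0+(\beta r)^2]$.
\end{enumerate}
\end{thm}

For Theorem \ref{thm:top} we need two integral estimates, both based on the work of Cheeger and Naber \cite{CN15}.

\begin{thm}[\cite{HM15}, {\cite[Proposition 3.5]{LW26}}]\label{thm:L2}
Let $(M,g,f)\in\MM(A)$ and $L>1$. Then $\int_{\{f\le L\}}|\Rm|^2\le C(A,L)$. If $f(x)$ is sufficiently large in terms of $A$ and $L$, then the ball $B=B(x,Lf(x)^{-1/2})$ satisfies
\[
f(x)^2|B|+\int_B|\Rm|^2\le C(A,L).
\]
\end{thm}

Let $X_s$ be the diffusion generated by $\Delta_f$, and let $P_s$ be its semigroup. The diffusion exists for all time because $\Rc+\na^2f\ge0$. If $X_0=x$, then the law of $X_s$ is the image under $\varphi_{-s}$ of the conjugate heat kernel measure based at $(x,-1)$, taken at time $-e^s$.

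\begin{lem}\label{lem:diffusion}
Let $X_0=x$ and $N=f(x)-2$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Suppose $1\le e^s\le N$. Then $f(X_s)$ has mean $2+e^{-s}N$ and variance at most $6e^{-s}N(1-e^{-s})$. With probability at least $1-24e^s/N$,
\[
\tfrac12e^{-u}N<f(X_u)-2<\tfrac32e^{-u}N\qquad\text{for all }u\in[0,s].
\]
\item Suppose $4\le a<f(x)<b$. Then $f(X_s)$ reaches $a$ almost surely. The probability that it reaches $b$ first is at most $e^{(f(x)-b)/2}$.
\item We have $P_sR\le 2/(1-e^{-s})$. For bounded measurable $H$, we have $|\na P_1H|\le\sup|H|$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:ids}, $W_u=e^u(f(X_u)-2)$ is a local martingale. Fatou's lemma gives $P_uf(x)\le2+e^{-u}N$. Since $|\na f|^2\le f$, the expected quadratic variation of $W$ on $[0,s]$ is at most
\[
2\int_0^se^{2u}(2+e^{-u}N)\,du\le 6N(e^s-1).
\]
Thus $W$ is a square integrable martingale, and (i) follows from Doob's maximal inequality.

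On $\{f\ge4\}$ we have $\Delta_ff\le-2$ and
\begin{align}\label{eq:super}
\Delta_fe^{f/2}\le(1-f/4)\,e^{f/2}\le0 .
\end{align}
Optional stopping proves (ii).

The mean of the scalar curvature against a conjugate heat kernel, at backward time $\tau$, is at most $2/\tau$ \cite[Corollary 3.20]{LW24}. With $\tau=e^s-1$, this is the first estimate in (iii). The second is the reverse Poincar\'e inequality for $\Rc+\na^2f\ge0$ \cite[Section 4.7]{BGL}.
\end{proof}

\section{Spreading and persistence of necks}

Fix $A$. A \emph{cylinder} is a product $\CC=S\times\R^{4-m}$ of scalar curvature $1$. Here either $m=2$ and $S$ is a round $S^2$ or $\RP^2$, or $m=3$ and $S$ is a round $S^3/\Gamma$ with $|\Gamma|\le e^A$. There are finitely many cylinders, and always $\operatorname{diam}S<8$.

\begin{defn}
A point $x$ with $R(x)>0$ is an $(\ep,\CC)$-neck if, on the ball of radius $\ep^{-1}$, the pointed manifold $(M,R(x)g,x)$ is $\ep$-close in $C^{[1/\ep]}$ to $\CC$ with some base point.
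\end{defn}

There are $\eta_0=\eta_0(A)>0$ and $\alpha=\alpha(A)\in(0,\frac14)$ such that at every $(\eta_0,\CC)$-neck $x$,
\begin{align}\label{eq:neck}
\tfrac12R^2\le\Delta R+2|\Rc|^2\le2R^2,
\end{align}
and, with $r=R(x)^{-1/2}$,
\begin{align}\label{eq:neck2}
|B(x,r)|\ge\alpha r^4,\qquad |\Rm|\le10r^{-2}\quad\text{on }B(x,r).
\end{align}

The next lemma is where the Killing field enters. A normalized limit of $K$ may be a pure rotation of $S^2$, since $K$ could be a screw motion of very small pitch. For this reason we use the whole group that $K$ generates.

Let $G$ be the closure of the flow of $K$ in the isometry group. It is connected, and it is compact because it preserves the proper function $f$.

\begin{lem}[Spreading]\label{lem:spread}
For every $\eta>0$ there is $\ep=\ep(A,\eta)\in(0,\eta)$ with the following property. Let $(M,g,f)\in\KK(A)$, and let $x$ be an $(\ep,\CC)$-neck with $R(x)+R(x)^{-1}\le\ep f(x)$. Let $\Sigma$ be the component of $\{f=f(x)\}$ through $x$. Then:
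\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\Sigma$ lies within distance $10R(x)^{-1/2}$ of the orbit $Gx$;
\item every $w\in\Sigma$ is an $(\eta,\CC)$-neck, and $\frac12R(x)\le R(w)\le2R(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $\ep$, (ii) follows from (i), because $G$ acts by isometries. Suppose that (i) fails along a sequence with $\ep_i\to0$. Put $Q_i=R(x_i)$, and measure distances with $Q_ig_i$. We may assume that $(M_i,Q_ig_i,x_i)$ converges to a fixed cylinder $\CC$.

Consider the functions
\[
\zeta_i=\sqrt{Q_i/f_i(x_i)}\,\big(f_i-f_i(x_i)\big).
\]
By \eqref{eq:shrinker}, on bounded balls we have $|\na\zeta_i|\to1$ and
\[
|\na^2\zeta_i|\le C\big(Q_i^{1/2}+Q_i^{-1/2}\big)f_i(x_i)^{-1/2}\to0 .
\]
Hence, along a subsequence, $\zeta_i$ converges smoothly to a Euclidean coordinate $\zeta$ on $\CC$. The level set of $f_i$ through $x_i$ converges to $\{\zeta=0\}$. If $m=3$, this hypersurface is compact with diameter less than $8$, so (i) holds for large $i$.

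Let $m=2$. Let $y$ be the other Euclidean coordinate, vanishing at the base point, and transplant it to large balls in $M_i$. Write $\gamma_t$ for the flow of $K_i$.

An isometry of $\CC$ that preserves $\zeta$ takes $dy$ to $\pm dy$. By compactness, $d(y\circ\gamma)=\pm dy+o(1)$ on $B(x_i,500)$, uniformly among the $\gamma\in G_i$ with $d(\gamma x_i,x_i)\le100$. The sign cannot change along a path of such elements. So it is positive for $\gamma_t$, as long as the orbit of $x_i$ has not left $B(x_i,100)$.

\textbf{Claim:} For large $i$, the orbit of $x_i$ leaves $B(x_i,50)$.

\emph{Proof of Claim}: Otherwise, along a subsequence, the sign is positive on all of $G_i$. The Haar average $\bar y_i=\int_{G_i}y\circ\gamma\,d\gamma$ is defined on $B(x_i,500)$ and satisfies
\[
K_i\bar y_i=0,\qquad d\bar y_i=dy+o(1).
\]
Thus the map $(\bar y_i-\bar y_i(x_i),\zeta_i)$ converges in $C^1$ to the projection $S\times\R^2\to\R^2$. Its fiber through $x_i$ is a closed surface diffeomorphic to $S$, and $K_i$ is tangent to it. Since $\chi(S)\ne0$, the field $K_i$ vanishes somewhere on this fiber. But there $f_i\to\infty$ and $\na f_i\neq0$. This contradicts \eqref{eq:K} and proves the Claim.

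Follow the orbit until it first reaches distance $50$ from $x_i$. Along this arc $\zeta_i=0$, so $y$ runs from $0$ to a value $c$ with $|c|\ge40$. The inverse elements satisfy $d(\gamma_{-t}x_i,x_i)=d(\gamma_tx_i,x_i)$ and
\[
y(\gamma_{-t}x_i)=-y(\gamma_tx_i)+o(1).
\]
Hence $y$ takes every value in $[-30,30]$ on $G_ix_i\cap B(x_i,51)$. It follows that every point of the level set in $B(x_i,20)$ has distance less than $10$ from $G_ix_i$.

By invariance, no point of the level set has distance from $G_ix_i$ in $[10,20)$. Since $\Sigma_i$ is connected, (i) holds for large $i$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:rigid}
After decreasing $\eta_0$, the following holds. Let $V^3\times\R$ be a complete product Ricci flow on $(-\infty,0)$ in which every point, at every time, is an $(\eta_0,\CC)$-neck. Then each time slice is homothetic to $\CC$.
\end{lem}

\begin{proof}
By \eqref{eq:neck} we have $\partial_tR\ge R^2/2$, so $R\le2/|t|$.

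If $m=3$, then $V$ is compact and has uniformly pinched positive curvature. By \cite{Ha82}, for some $\lambda>0$ the maximum of $|\Rc-\frac13Rg|^2R^{\lambda-2}$ on $V$ is nonincreasing in $t$. This maximum tends to zero as $t\to-\infty$. So $V$ is round.

If $m=2$, then $V$ is covered by necks and is an $S$-bundle over $\R$ or $S^1$. Its universal cover has two ends, and it has nonnegative sectional curvature by \cite[Corollary 2.4]{Chen}. By the splitting theorem and the strong maximum principle, this cover is the product of $\R$ and an ancient flow on $S^2$. The latter has $|t|R\le2$, so it is round \cite[Section 26]{Ha95}. Finally, the base cannot be $S^1$. Its length would be constant in time, whereas the radius of the sphere tends to infinity as $t\to-\infty$.
\end{proof}

We now fix the following constants, which depend only on $A$:
\[
\eta=\eta_0/2,\qquad \ep=\ep(A,\eta),\qquad \theta=\min\{\beta^2/2,\,1/4\}.
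\]
Here $\beta$ corresponds to $\alpha$ in Theorem \ref{thm:quoted}(iv).

Suppose that an open arc of a flow line of $\na f$ consists of points to which Lemma \ref{lem:spread} applies. Then the level components through these points contain no critical point of $f$. They are carried to one another by the flow of $\na f/|\na f|^2$, so their union is a tube.

\begin{prop}[Persistence]\label{prop:persist}
Let $(M_i,g_i,f_i)\in\KK(A)$, $y_i\in M_i$, $U_i\to\infty$ and $\sigma_i\to0$. Suppose that $\theta\le R\le\sigma_if_i$ at $\varphi_{-u}(y_i)$ for $u\in[0,U_i]$, and that these points are $(\ep,\CC)$-necks for $u\in(0,U_i]$. Then every subsequence of $(M_i,R(y_i)g_i,y_i)$ has a further subsequence that converges smoothly to $\CC$.
\end{prop}

\begin{proof}
For large $i$, Lemma \ref{lem:spread} applies at $\varphi_{-u}(y_i)$ for all $u\in(0,U_i]$. Let $\Sigma_u$ be the corresponding level components. Put $Q_i=R(y_i)$ and
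\[
\tilde g_i(t)=Q_i\,g_i(-1+t/Q_i)=(Q_i+|t|)\,\varphi_{-u(t)}^*g_i,\qquad u(t)=\log(1+|t|/Q_i).
\]
Since $Q_i\ge\theta$, the function $u(t)$ is uniformly bounded on bounded intervals. Integrating \eqref{eq:neck} along the worldline of $y_i$ gives, on such intervals,
\begin{align}\label{eq:world}
(1+2|t|)^{-1}\le R_{\tilde g_i}(y_i,t)\le1 .
\end{align}

Let $t$ range over a compact subset of $(-\infty,0)$, and fix $L$. The map $\varphi_{-u(t)}$ sends $B_{\tilde g_i(t)}(y_i,L)$ to a $g_i$-ball of radius at most $LQ_i^{-1/2}$. The oscillation of $\log f_i$ on that ball is
\[
O\big(L(Q_if_i(y_i))^{-1/2}\big)=o(Q_i^{-1}).
\]
On the other hand, $u(2t)-u(t)$ and $u(t)-u(t/2)$ are at least $cQ_i^{-1}$, and $\log f_i$ changes at rate at least $\frac12$ along the flow line. For large $i$, the ball therefore lies in the tube between $\Sigma_{u(2t)}$ and $\Sigma_{u(t/2)}$.

By Lemma \ref{lem:spread} and \eqref{eq:world}, every point of $B_{\tilde g_i(t)}(y_i,L)$ is then an $(\eta,\CC)$-neck with
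\[
(4+16|t|)^{-1}\le R_{\tilde g_i(t)}\le4 .
\]
These bounds do not depend on $L$. By \eqref{eq:neck2} and Hamilton's compactness theorem, a subsequence converges to a complete Ricci flow on $(-\infty,0)$ that consists of $(\eta_0,\CC)$-necks.

Next consider the functions
\[
\sqrt{Q_i/f_i(y_i)}\,\big(F_i(\cdot,-1+t/Q_i)-f_i(y_i)\big).
\]
By \eqref{eq:F}, they subconverge to a function that is independent of time, has unit gradient and has zero Hessian. So the limit flow splits off a line. By Lemma \ref{lem:rigid} it is a shrinking copy of $\CC$, and its scalar curvature is at most $1$ by \eqref{eq:world}.

Apply Theorem \ref{thm:quoted}(iv) at a fixed negative time close to $0$. This gives uniform curvature bounds up to time $0$ on every fixed ball. By Shi's estimates, the convergence is smooth at time $0$ as well.
\end{proof}

By Proposition \ref{prop:persist}, we can fix $\sigma=\sigma(A)\in(0,\frac14)$ with $\sigma(1+\theta^{-2})\le\ep$ and the following property.

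\begin{itemize}
\item[$(*)$] Suppose that $\theta\le R\le\sigma f$ at $\varphi_{-u}(y)$ for $u\in[0,\sigma^{-1}]$, and that these points are $(\ep,\CC)$-necks for $u>0$. Then $y$ is an $(\ep/2,\CC)$-neck.
\end{itemize}

\section{Structure theorem}

\begin{defn}
A point $z$ is a $\delta$-seed if there is a cylinder $\CC=S\times\R^{4-m}$ such that, for all $|u|\le\delta^{-1}$, the point $\varphi_u(z)$ is a $(\delta,\CC)$-neck at which $|R-m/2|\le\delta$ and $f\ge\delta^{-1}$.
\end{defn}

We first show that every distant point whose curvature is not small lies above a seed.

\begin{prop}\label{prop:seed}
For every $\delta>0$ there is $\Lambda=\Lambda(A,\delta)\ge\delta^{-1}$ with the following property. If $(M,g,f)\in\KK(A)$ and $f(x)\ge\Lambda$, then one of the following holds.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $|\Rm|(x)\le\Lambda/f(x)$.
\item There is a $\delta$-seed $z$ with $f(z)\le\Lambda$ such that $x$ and $z$ lie in the same component of $\{f>f(z)/4\}$.
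\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $x_i\in M_i$ are counterexamples with $\Lambda_i\to\infty$. The numbers $s$ satisfying
\[
\Lambda_i^{1/4}\le e^{-s}(f_i(x_i)-2)\le\Lambda_i^{1/2}
\]
form an interval whose length and left endpoint tend to infinity. By Theorem \ref{thm:quoted}(i) and the pigeonhole principle, it contains a number $s_i$ for which $\tau_i=e^{s_i}-1$ satisfies the hypothesis of Theorem \ref{thm:quoted}(iii). Let $Y$ be the limit, and put $\ell_i=e^{-s_i}(f_i(x_i)-2)$.

Under $\varphi_{-s_i}$, the slice $t=-1$ of the rescaled flow becomes $(M_i,(1+\tau_i^{-1})g_i)$, and its conjugate heat kernel measure becomes the law of $X_{s_i}$. By Lemma \ref{lem:diffusion}(i), with probability tending to $1$, the path from $x_i$ stays in $\{f_i>\ell_i/2\}$ and ends in $\{f_i<2\ell_i\}$.

A small ball in the regular part of $Y$ has positive measure. We can therefore choose endpoints $z_i$ of such paths that subconverge to a regular point of $Y$. Then $f_i(z_i)\to\infty$ and $f_i(z_i)\le\Lambda_i$, and $x_i$ is joined to $z_i$ inside $\{f_i>f_i(z_i)/4\}$.

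By \eqref{eq:shrinker}, the functions $2\sqrt{f_i}-2\sqrt{f_i(z_i)}$ subconverge on the regular part of $Y$ to a function with parallel unit gradient. In an orbifold chart, this gradient extends to the origin and is fixed by the isotropy group. That group acts freely on $S^3$, so it is trivial.

Thus $Y$ is smooth and splits off a line. Since $\boldsymbol\mu(Y)\ge-A$, the three-dimensional classification leaves three cases.

\textbf{Case (i)}: $Y=\R^4$. Then $\NN_{x_i}(\tau_i)\to0$. Theorem \ref{thm:quoted}(ii) gives
\[
|\Rm|(x_i)\le C\tau_i^{-1}\le C\Lambda_i^{1/2}/f_i(x_i),
\]
so $x_i$ is not a counterexample for large $i$.

\textbf{Case (ii)}: $Y=(S^2\times_{\Z_2}\R)\times\R$. The level components through $z_i$ converge to $S^2\times_{\Z_2}\R$. So they contain points, moving slowly away from $z_i$, at which the pointed limit is $S^2\times\R^2$. By Lemma \ref{lem:spread}, with $\eta$ arbitrarily small, the limit at $z_i$ is also $S^2\times\R^2$. Hence this case does not occur.

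\textbf{Case (iii)}: $Y$ is homothetic to a cylinder. The convergence holds on all compact time intervals in $(-\infty,0)$. At time $t$, the worldline through $z_i$ corresponds to $\varphi_u(z_i)$ with $u=-\log|t|+o(1)$. Hence $z_i$ is a $\delta$-seed for large $i$, which is again a contradiction.
\end{proof}

\begin{prop}\label{prop:fate}
Let $\delta$ be sufficiently small in terms of $A$. Let $z$ be a $\delta$-seed in $(M,g,f)\in\KK(A)$, and put $a=f(z)/8$. Then the component $\Omega$ of $\{f>a\}$ through $z$ is of kind \textnormal{(A)} or \textnormal{(B)} in Theorem \ref{thm:structure}. The constant $C$ in \textnormal{(A)} and \textnormal{(B)} does not depend on $\delta$.
\end{prop}

\begin{proof}
Write $z_u=\varphi_u(z)$. The flow line crosses the level $a$ at some $u\in[-6,0]$. Let $u_*\in(\delta^{-1},\infty]$ be the first positive time at which $R(z_u)=\theta$ or $R(z_u)=\sigma f(z_u)$.

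By $(*)$ and continuity, $z_u$ is an $(\ep,\CC)$-neck up to time $u_*$. So Lemma \ref{lem:spread} applies along this arc. The level components through it form a tube $T$ starting at the level $a$; we denote the one at level $c$ by $\Sigma(c)$. On $\overline T$ we have $|\Rm|\le10R$ and $R\le2\sigma f\le f/2$. By \eqref{eq:ids} and \eqref{eq:neck}, the function $r(u)=R(z_u)$ satisfies
\begin{align}\label{eq:ode}
\tfrac12r^2-r\le r'\le2r^2-r .
\end{align}

\textbf{Case (i)}: $u_*=\infty$.

Then $\Omega=T$. We have $r\le4$, since otherwise \eqref{eq:ode} would make $r$ blow up in finite time. For any $u_i\to\infty$, apply Proposition \ref{prop:persist} with $y_i=z_{u_i}$ and $U_i=u_i/2$. It shows that $z_u$ is an $(o(1),\CC)$-neck as $u\to\infty$. Therefore
\[
r'=\big(2/m+o(1)\big)r^2-r.
\]
Since $\theta\le r\le4$, this forces $r\to m/2$. By Lemma \ref{lem:spread}(i), the end is cylindrical.

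\textbf{Case (ii)}: $r(u_*)=\theta$.

Every point $y$ of the top level component is an $(\eta,\CC)$-neck with $R(y)\le2\theta\le\beta^2$. By \eqref{eq:neck2} and Theorem \ref{thm:quoted}(iv), we have $|\Rm_{g(t)}|(y)\le1$ for all $t\in[-1,0)$. By self-similarity,
\[
|\Rm|(\varphi_u(y))\le e^{-u}\le f(y)/f(\varphi_u(y))\qquad\text{for all }u\ge0 .
\]
So the tube extends to infinity without meeting a critical point. The extended tube equals $\Omega$, and it is a conical end.

\textbf{Case (iii)}: $r(u_*)=\sigma b$, where $b=f(z_{u_*})$.

For small $\delta$ we have $b\ge100a$ and $b\ge\delta^{-1}$. By \eqref{eq:ode}, $(1/r)'\ge-2$. Also, $f(z_u)$ increases at rate at least $b/4$ while $f(z_u)\ge b/2$. Integrating backward from $u_*$ and using Lemma \ref{lem:spread}(ii), we get
\begin{align}\label{eq:thin}
R\ge\frac{b}{2\big(\sigma^{-1}+8(b-f)\big)}\qquad\text{on }T\cap\{f\ge b/2\}.
\end{align}

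For $f(x)>a$, let $H(x)$ be the probability that the diffusion from $x$ first meets $\{f=a\}$ at a point of $\Sigma(a)$. Set $H=0$ elsewhere. Let $U$ be the open $\frac1{100}$-neighborhood of $\Sigma(b)$.

\textbf{Claim 1}: $H\ge\frac34$ on $U$.

\emph{Proof of Claim 1}: A path from $\Sigma(b-20)$ that reaches the level $a$ before the level $b$ stays in $T$ until then. So $H\ge1-e^{-10}$ on $\Sigma(b-20)$, by Lemma \ref{lem:diffusion}(ii). For small $\delta$, each point of $U$ is within distance $\frac1{50}$ of $\Sigma(b-20)$.

By the Markov property, $|H-P_1H|$ is at most the probability of reaching the level $a$ by time $1$. On $\{f\ge b/2+2\}$, Lemma \ref{lem:diffusion}(i) bounds this by $48e/b\le\frac1{100}$. Since $P_1H$ is $1$-Lipschitz, Claim 1 follows.

\textbf{Claim 2}: $|f-b|\le C_1(A)$ on $U\setminus T$.

\emph{Proof of Claim 2}: Let $x\in U\setminus T$. If $f(x)\le b-20$, then a path from $x$ must climb to the level $b$ in order to exit through $\Sigma(a)$. This gives $H(x)\le e^{-10}$, contrary to Claim 1.

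Now suppose that $f(x)=b+d$ with $d\ge900$. Since $x\in U$, we have $d\le\sqrt b$. Put $h=30\sqrt d\le d$ and $N=f(x)-2$. Define $s$ by
\[
2+e^{-s}N=b-h,\qquad\text{that is,}\qquad 1-e^{-s}=(d+h)/N .
\]
By Lemma \ref{lem:diffusion}(i), $f(X_s)$ has mean $b-h$ and variance at most $12d$. Consider the following four events.
\begin{enumerate}[label=(\alph*)]
\item The path first meets the level $a$ in $\Sigma(a)$. By Claim 1, this has probability at least $\frac34$.
\item $|f(X_s)-(b-h)|<h/2$. By Chebyshev's inequality, this fails with probability less than $0.06$.
\item The path stays above the level $a$ up to time $s$. By Lemma \ref{lem:diffusion}(i), this fails with probability at most $24/(b-h-2)\le0.01$.
\item After time $s$, the path reaches the level $a$ before the level $b$. Given (b), this fails with probability at most $e^{-h/4}\le0.01$, by Lemma \ref{lem:diffusion}(ii).
\end{enumerate}
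All four occur together with probability at least $\frac12$. In that event, the path runs from $X_s$ to $\Sigma(a)$ inside $\{a<f<b\}$. Hence $X_s\in T\cap\{f\ge b-2h\}$.

Combining \eqref{eq:thin} with Lemma \ref{lem:diffusion}(iii), we obtain
\[
\frac{b}{4(\sigma^{-1}+16h)}\le P_sR(x)\le\frac{2N}{d+h}\le\frac{4b}{d}.
\]
Thus $d\le16\sigma^{-1}+7680\sqrt d$, which proves Claim 2.

\textbf{Claim 3}: If $x\notin T$ and $\rho=d(x,\Sigma(b))\le\frac1{200}$, then $\rho\le C_2(A)\,b^{-1/2}$.

\emph{Proof of Claim 3}: We may assume $\rho>0$. The ball $B(x,\rho)$ does not meet $\partial T$, so it lies in $U\setminus T$. Hence $|f-b|\le C_1$ on it. The volume comparison of Wei and Wylie \cite[Theorem 1.2]{WW} gives
\[
\int_{B(x,\rho)}e^{-f}\le2^{4+4C_1}\int_{B(x,\rho/2)}e^{-f}.
\]
On the other hand, the positive supersolution in \eqref{eq:super} gives
\[
\int(f/4-1)\,\xi^2e^{-f}\le\int|\na\xi|^2e^{-f}
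\]
for every Lipschitz function $\xi$ that vanishes outside $B(x,\rho)$. Take $\xi=1$ on $B(x,\rho/2)$ with $|\na\xi|\le2/\rho$. Then $b/8\le2^{6+4C_1}\rho^{-2}$, which proves Claim 3.

Choose $\delta$ so small that $C_2b^{-1/2}<\frac1{400}$. By Claim 3, the set
\[
Z=\{x\notin T:\ d(x,\Sigma(b))<\tfrac1{200}\}
\]
is compact. The connected set $T\cup Z$ is open and closed in $\{f>a\}$. Therefore $\Omega=T\cup Z$ and $\partial Z=\Sigma(b)$, and $\Omega$ is of kind (B).
\end{proof}

\emph{Proof of Theorem \ref{thm:structure}}: Fix $\delta=\delta(A)$ as in Proposition \ref{prop:fate}, and take $\Lambda$ from Proposition \ref{prop:seed}. Choose a maximal $1$-separated family $\{z_j\}$ of $\delta$-seeds in $\{f\le\Lambda\}$. The volume bounds of Section 2 show that it has at most $C(A)$ members. Let $\Omega_j$ be the component of $\{f>f(z_j)/8\}$ through $z_j$. By Proposition \ref{prop:fate}, it is of kind (A) or (B).

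Suppose that $f(x)\ge\Lambda$ and $|\Rm|(x)>\Lambda/f(x)$. Proposition \ref{prop:seed} joins $x$ to a seed $z$ inside $\{f>f(z)/4\}$. This seed lies in some ball $B(z_j,1)$, on which $f\ge f(z_j)/2$. Hence $x\in\Omega_j$. \qed

\section{Proof of the main theorems}

\emph{Proof of Theorem \ref{thm:main}}: Since $K$ is a Killing field with $Kf=0$, it commutes with $\na f$. So $\varphi_u$ preserves the zero set of $K$, and every isolated zero is a critical point of $f$. Consequently $(M,g,f)\in\KK(A)$ for some $A$, and Theorem \ref{thm:structure} applies.

Let $c\ge\Lambda$ be large, and in particular larger than all values of $f$ on the sets $\Omega_j$ of kind (B). Each component of $\{f>c\}$ either lies in a set $\Omega_j$ of kind (A), or is disjoint from all the $\Omega_j$. In the second case, $|\Rm|\le\Lambda/f$ on it.

Thus the curvature is bounded. For large $c$, the identity $|\na f|^2=f-R$ shows that $f$ has no critical point in $\{f\ge c\}$. So this set is diffeomorphic to $\{f=c\}\times[c,\infty)$. Its finitely many components are conical or cylindrical ends. \qed

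\medskip

\emph{Proof of Theorem \ref{thm:top}}: If $M$ splits off a line, the bounds follow from the three-dimensional classification. Otherwise $Kf=0$, and $(M,g,f)\in\KK(A)$ as above.

The fundamental group of a shrinker is finite \cite{Wy}. The universal cover also lies in $\KK(A)$, and its rational Betti numbers and number of ends are at least those of $M$. So we may assume that $M$ is simply connected. All constants below depend only on $A$.

Apply Theorem \ref{thm:structure}. There are at most $C$ intervals $[b_j-C,b_j+C]$. Hence we can choose a level $c$ outside all of them, with $\Lambda+100\le c\le C_3$. On $\{f=c\}$ we have $|\Rm|\le C_4$ and $|\na f|^2\ge c/2$.

Each component of $\{f\ge c\}$ is either a product $\Sigma\times[c,\infty)$, or a product $\Sigma\times[c,b_j]$ closed off by a cap $Z_j$. Closed three-manifolds have Euler characteristic zero. Therefore
\begin{align}\label{eq:chi}
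|\chi(M)|\le|\chi(\{f\le c\})|+\sum\nolimits_j|\chi(Z_j)|.
\end{align}

Let $D$ be a compact domain whose boundary has second fundamental form $\mathrm{II}$. The Chern--Gauss--Bonnet formula gives
\begin{align}\label{eq:CGB}
|\chi(D)|\le C\int_D|\Rm|^2+C\int_{\partial D}\big(|\Rm||\mathrm{II}|+|\mathrm{II}|^3\big).
\end{align}
For $D=\{f\le c\}$, the first integral is bounded by Theorem \ref{thm:L2}. The integrand of the second is bounded because $|\mathrm{II}|\le|\na^2f|/|\na f|$. The area of $\partial D$ is bounded because
\[
\int_{\partial D}|\na f|=\int_D(2-R)\le2|D|.
\]
Hence $|\chi(\{f\le c\})|\le C_5$.

Now let $Z$ be a cap, with boundary at the level $b$. Its boundary may be very long at the scale $b^{-1/2}$, so we distinguish two cases.

\textbf{Case (i)}: $K$ has no zero in $Z$.

Since $K$ is tangent to $\partial Z$, the Poincar\'e--Hopf theorem on the double of $Z$ gives $\chi(Z)=0$.

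\textbf{Case (ii)}: $K$ vanishes at a point $q\in Z$.

Then $G$ fixes $q$, so the distance from $q$ is constant on each orbit. By Lemma \ref{lem:spread}(i), $\partial Z$ lies within distance $10(\sigma b)^{-1/2}$ of a single orbit. By Claim 3 in Proposition \ref{prop:fate}, every point of $Z$, including $q$, is within distance $C_2b^{-1/2}$ of $\partial Z$. It follows that
\[
Z\subset B\big(q,Lf(q)^{-1/2}\big),
\]
where $L$ depends on $A$ but not on $\delta$.

Since $b\ge\delta^{-1}$, we may assume that $\delta$ was chosen so small that Theorem \ref{thm:L2} applies to this ball. Then $\int_Z|\Rm|^2\le C$ and $|Z|\le Cb^{-2}$. Consequently,
\[
\int_{\partial Z}|\na f|=\int_Z(R-2)\le Cb^{-1},
\]
so the area of $\partial Z$ is at most $Cb^{-3/2}$. On $\partial Z$ we have $|\Rm|\le Cb$ and $|\mathrm{II}|\le C\sqrt b$. Thus \eqref{eq:CGB} gives $|\chi(Z)|\le C_6$.

By \eqref{eq:chi}, $|\chi(M)|$ is bounded.

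Each end of $M$ contains a unit ball centered on $\{\sqrt f=\sqrt c+1\}$. These balls are disjoint, lie in $\{\sqrt f\le\sqrt c+2\}$, and have volume bounded below. So the number $k$ of ends is bounded.

Since $M$ is simply connected, $b_1(M)=0$. If $M$ is closed, then $b_3(M)=0$ and $b_2(M)=\chi(M)-2$. Otherwise, duality gives $b_3(M)=k-1$, and $b_2(M)=\chi(M)+k-2$. This bounds all the Betti numbers.

Finally, a closed manifold with a nontrivial Killing field carries an effective circle action. By Fintushel's theorem \cite{Fin} and the Poincar\'e conjecture, a closed simply connected four-manifold with such an action is a connected sum of copies of $S^4$, $\CP^2$, $\overline{\CP}{}^2$ and $S^2\times S^2$. A bound on $b_2(M)$ leaves finitely many possibilities. \qed

\begin{rem}\label{rem:open}
In the proof of Theorem \ref{thm:structure}, the Killing field is used only in Lemma \ref{lem:spread}, and only for $m=2$. Without it, the radius of the two-spheres may vary along a level set. The level sets could then approach a degenerate neckpinch as $f\to\infty$, and the curvature would be unbounded near a ray. Our argument does not exclude this, even when there is a Killing field that fixes a noncompact surface.
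\end{rem}

\end{document}
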